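# The uniformity conjecture for singular S-units

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the difference of two distinct singular moduli is an $S$-unit, then both discriminants are bounded by a fixed power of $\#S+2$. The bound is unconditional and effective. This proves Campagna's uniformity conjecture. It also makes the finiteness theorem of Herrero, Menares and Rivera-Letelier effective, and uniform in both moduli.

## 1. Introduction

A *singular modulus* is the $j$-invariant of a CM elliptic curve. It is an algebraic integer, and its discriminant is that of the endomorphism ring. For a finite set $S$ of primes, a nonzero algebraic integer is an *$S$-unit* if all prime factors of its norm lie in $S$.

**Previous results.**

- Habegger [Ha] proved that only finitely many singular moduli are units. Bilu, Habegger and Kühne [BHK] proved that none is. Li [Li] proved that no value $\Phi_m(x_1,x_2)$ of a modular polynomial at singular moduli is a unit.
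- Herrero, Menares and Rivera-Letelier [HMR] proved that, for fixed $S$ and a fixed singular modulus $x_2$, only finitely many singular moduli $x_1$ make $x_1-x_2$ an $S$-unit. Their proof is ineffective.
- Campagna [Ca] obtained effective bounds for fixed $x_2$ and special sets $S$, containing at most two supersingular primes. For $x_2=0$ his bound is conditional on GRH.
- Assing, Li, Wang and Xia [ALWX] proved, for two given CM curves, a lower bound polynomial in $m$ for the number of primes at which they become $m$-isogenous.

Campagna also made the following *uniformity conjecture* [Ca, Conjecture 1.5]: for each $s$, only finitely many singular moduli are $S$-units for some $S$ with $\#S=s$.

**New results.** Let $x_1\ne x_2$ be singular moduli of discriminants $\Delta_1,\Delta_2$. With $h$ the absolute logarithmic height, put
$$X=\max|\Delta_i|,\qquad H=\max h(x_i),\qquad N=|N_{\mathbb Q(x_1,x_2)/\mathbb Q}(x_1-x_2)|.$$

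**Theorem.** *There is an effectively computable absolute constant $C_0$ with the following property. Let $S$ be a finite set of primes with $X\ge(\#S+2)^{C_0}$, and let $N'$ be the prime-to-$S$ part of $N$. Then*
$$\frac{\log N'}{[\mathbb Q(x_1,x_2):\mathbb Q]}\ \ge\ \frac H4\ \ge\ \frac{\log X}4 .$$

**Corollary A.** *If $x_1-x_2$ is an $S$-unit, then $X<(\#S+2)^{C_0}$. Equivalently, $N$ has more than $X^{1/C_0}-2$ distinct prime factors.*

The case $x_2=0$ proves Campagna's conjecture. The bound is optimal up to the value of $C_0$, since for coprime fundamental discriminants every prime factor of $N$ is at most $|\Delta_1\Delta_2|/4$ [GZ].

**Corollary B.** *Let $x_1,x_2$ be singular moduli, possibly equal. If $\Phi_m(x_1,x_2)$ is an $S$-unit, then $m^2X<(\#S+2)^{C_0}$.*

*Proof.* Say $|\Delta_1|=X$. Write $x_1=j(z)$, where $z$ is a root of a primitive form with leading coefficient prime to $m$. Then $j(mz)$ has discriminant $m^2\Delta_1$, and $j(mz)-x_2$ divides $\Phi_m(x_1,x_2)$. Apply Corollary A. ∎

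**Method.** We start from the idea that Cojocaru and Papikian [CP], following Schoof [Sc], use to bound discriminants of endomorphism rings. The primes dividing the norm of a difference of $j$-invariants are governed by endomorphisms of the reductions, while the size of that norm is governed by the position of CM points in the fundamental domain. They use this comparison to bound one prime from above. We use it to bound the number of primes from below.

Roughly, we show that a prime $p$ accounts for a proportion $O(\log p/(p\log X))$ of $\log N$. We express the number of isomorphisms modulo $p$ through local densities, in the spirit of [GZ] and of Linnik's basic lemma [ELMV]. We then use an upper-bound sieve, as Khayutin [Kh] does for correlations of CM points. A Siegel zero weakens the sieve bound but increases $H$ by the same factor, which makes the proof effective. A related compensation occurs in [BHK].

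**Conventions.** Write $\Delta_i=f_i^2D_i$ with $D_i$ fundamental, and $K_i=\mathbb Q(\sqrt{D_i})$. Let $E_i/K_i(x_i)$ be a curve with invariant $x_i$. The symbols $\mathbb E$ and $\mathbb P$ refer to Haar-random $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, and $E^{\sigma\tau}$ means $\sigma(\tau E)$. For a negative discriminant $-R$, put $\chi_R=\left(\frac{-R}{\cdot}\right)$. The letters $p,\ell$ denote primes, $v_p(p)=1$, and $\omega(n)$ counts distinct prime factors.

We assume throughout that $X$ is large. All implied constants are effective and depend at most on parameters $\varepsilon,\eta,\kappa$. The constant $\delta>0$ depends at most on $\eta$ and may decrease from line to line.

## 2. Heights and L-values

Let $x$ be a singular modulus of discriminant $\Delta=f^2D$, and put $\chi=\chi_{|D|}$. The Chowla–Selberg and Nakkajima–Taguchi formulas give (see [BHK, §4])
$$h(x)\ge 3\log|\Delta|+6\frac{L'}{L}(1,\chi)-O(\log\log 3|\Delta|),\qquad h(x)\ge \frac3{\sqrt5}\log|\Delta|-O(1).\tag{1}$$
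The Hadamard product gives
$$\frac{L'}{L}(t,\chi)\ge-\tfrac12\log|D|-O(1)\qquad(1\le t\le2).\tag{2}$$
Hence
$$\Theta:=\frac H{\log X}\ge1,\qquad 2\log(f_1f_2)\le\tfrac23H+O(\log\log X).\tag{3}$$
Put
$$\theta(R,T)=L(1,\chi_R)^{-1}\prod_{\ell\le T}(1-\chi_R(\ell)/\ell)^{-1}.$$

**Lemma 1.** *Let $-R_i$ be the discriminant of an order of $K_i$, with $R_i\le X^2$, and let $X^\eta\le T\le X^3$.*

*(a) $\theta(R_i,T)\ll\Theta$ and $L(1,\chi_{R_i})^{-1}\ll H$.*

*(b) If $K_1\ne K_2$, then $\theta(R_1,T)\,\theta(R_2,T)\ll\Theta$.*

*(c) For any negative discriminant $-d$ and $z\ge y\ge d$, we have $\sum_{y<\ell\le z}\chi_d(\ell)/\ell\le O(1)$.*

*Proof.* For any real character, $\prod_{\ell\le T}(1-\chi(\ell)/\ell)^{-1}\asymp L(1+1/\log T,\chi)$. So (c) follows by integrating (2).

Only $O(1)$ primes $\ell>T$ divide $R_i$. Thus $\theta(R_i,T)\asymp L(1+1/\log T,\chi)/L(1,\chi)$ with $\chi=\chi_{|D_i|}$.

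By [MV, Theorems 11.3, 11.4, 11.7], there is an absolute $c_0>0$ such that $L(s,\chi)$ has at most one zero $\beta\in[1-c_0/\log X,1]$, and such a zero exists for at most one of two distinct fields $K_i$. Moreover,
$$\frac{L'}{L}(t,\chi)=\frac1{t-\beta}+O(\log X)\qquad(1\le t\le 2),$$
with the first term omitted if there is no $\beta$.

Without $\beta$, integration gives $\theta\ll1$. With $\beta$, it gives $\theta\ll1+((1-\beta)\log X)^{-1}$, while (1) gives $(1-\beta)^{-1}\ll H$. This proves (b) and the first part of (a). The second part follows by taking $T=X$. ∎

## 3. A sieve bound

A polynomial is *primitive* if its coefficients generate the unit ideal.

**Lemma 2.** *Let $P\in\mathbb Z_\ell[t]$ be primitive of degree at most 2. The set where $\ell^k\mid P(t)$ lies in at most two classes modulo $\ell^{\lceil k/2\rceil}$. If $\operatorname{disc}P\neq0$, its measure is also at most $2\ell^{-k}|\operatorname{disc}P|_\ell^{-1/2}$.*

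*Proof.* Factor $P=L_1L_2$ over $\overline{\mathbb Z}_\ell$, with $L_i$ primitive of degree at most one. For $r<1$, the inequality $|L_i(t)|\le r$ confines $t$ to a disc of radius $r$. If $\ell^k\mid P(t)$, the smaller $|L_i(t)|$ is at most $\ell^{-k/2}$. The larger is at least $|\mathrm{Res}(L_1,L_2)|=|\operatorname{disc}P|^{1/2}$. ∎

The next lemma is a variant of the bounds of Shiu [Sh] and Nair [Na], proved by their method, which goes back to Erdős.

**Lemma 3.** *Let $\kappa\ge1$, let $I$ be an interval of length $T\ge2$, and let $q\le T^{1/100}$ be a positive integer. Let $P\in\mathbb Z[t]$ be primitive of degree at most 2, with $|P|\le T^\kappa$ on $I$. For each $\ell$ let $F_\ell\ge0$ be a function on $\{a\in\mathbb Z_\ell:P(a)\ne0\}$ with finite integral $\mu_\ell$. Assume:*

1. *$F_\ell$ is constant on each class $a+\ell^{v_\ell(qP(a))+1}\mathbb Z_\ell$.*
2. *For $\ell\nmid q$, we have $F_\ell(a)\le\kappa(1+v_\ell(P(a)))$, and $F_\ell(a)=1$ if $\ell\nmid P(a)$.*

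*Then there is a set $\mathcal E$ of $O(T^{99/100})$ integers, containing the integer zeros of $P$, such that*
$$\sum_{a\in (I\cap\mathbb Z)\setminus\mathcal E}\ \prod_\ell F_\ell(a)\ll T\prod_{\ell\le T}\mu_\ell .$$

*Proof.* Put $C_1=(2\kappa)^{80\kappa}$, $J=\log(2C_1)$, $Z=T^{1/20}$, $z=T^{1/80}$ and $z_j=z^{1/j}$. Multiply $q$ by all primes up to $e^{10J}$, which preserves conditions 1 and 2. We may assume that $T$ is large, so that $q\le z$.

Let $n_0$ be the part of $P(a)$ composed of primes dividing $q$. Put $a\in I$ in $\mathcal E$ if $P(a)=0$, if $n_0>Z$, or if $\ell^k\mid P(a)$ for some $\ell\le z$ with $\ell^k>Z$. There are $O(T^\varepsilon)$ possible values of $n_0$, and $2^{\omega(q)}\ll T^\varepsilon$. So Lemma 2 gives
$$\#\mathcal E\ll (T^{2\varepsilon}+z)\,TZ^{-1/2}\ll T^{99/100}.$$

For $a\notin\mathcal E$, write $|P(a)|=n_0\ell_1^{k_1}\ell_2^{k_2}\cdots$ with $\ell_1<\ell_2<\cdots$. Let $n$ be the longest initial product $\ell_1^{k_1}\cdots\ell_r^{k_r}$ that is at most $Z^2$ and involves only primes up to $z$. If there is a next prime $\ell_{r+1}\le z$, then $n>Z$, and we define $j$ by $z_{j+1}<\ell_{r+1}\le z_j$. Otherwise put $j=1$.

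In all cases $n$ has no prime factor above $z_j$, and $P(a)/(n_0n)$ has none up to $z_{j+1}$. The primes of this cofactor therefore contribute at most $C_1^{j+1}$ to $\prod F_\ell(a)$.

Fix $j,n_0,n$ and the class of $a$ modulo
$$W=\prod_{\ell\mid qn}\ell^{v_\ell(qn_0n)+1}\le q^2Z^5\le T^{1/2}.$$
On this class, $F_\ell$ and $v_\ell(P)$ are constant for $\ell\mid qn$. Let $\mu_{\ell,k}$ be the integral of $F_\ell$ over $\{v_\ell(P)=k\}$. For $\ell\nmid q$, the number $\mu_{\ell,0}\ge1-2/\ell$ is the proportion of non-roots modulo $\ell$. By Brun's upper-bound sieve, the number of relevant $a$ in the class is
$$\ll \frac TW\prod_{\ell\le z_{j+1},\ \ell\nmid qn}\mu_{\ell,0}\ \ll\ \frac TW\prod_{\ell\le z_j,\ \ell\nmid qn}\mu_{\ell,0}.$$

Put $\alpha=0$ if $j=1$, and $\alpha=J/\log z_j$ if $j\ge2$. Then $\alpha\le1/10$ and $(n/z)^\alpha\ge1$. Summing over the classes, $n_0$ and $n$, the contribution of $j$ is
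$$\ll T\,C_1^{j}e^{-Jj}\prod_{\ell\mid q}\mu_\ell\prod_{\ell\le z_j,\ \ell\nmid q}\ \sum_{k\ge0}\mu_{\ell,k}\ell^{\alpha k}.$$
Here $\mu_{\ell,k}\le2\kappa(1+k)\ell^{-\lceil k/2\rceil}$ and $\ell^\alpha\le e^J$. So the inner sum is $\mu_\ell(1+O(\alpha\log\ell/\ell))$, and the product of these error factors is $O(1)$. Since $\mu_\ell\ge1-2/\ell$ for $\ell\nmid q$, extending the product to all $\ell\le T$ costs $O(j^2)$. Finally, $\sum j^22^{-j}$ converges. ∎

## 4. Local densities

Let $A,B,C$ be the coefficients of a positive definite integral binary form. Let $m\ge1$ be an integer, and assume that $m=1$ or $A=1$. Put
$$R=4AC-B^2,\qquad c=\gcd(A,B,C),\qquad d=4Am-b^2,$$
$$Q=Q(a,b)=mR-(Aa^2-Bab+Cb^2),$$
$$e=\gcd(R,\ 4Am-b^2,\ 4Cm-a^2,\ 2Bm-ab).$$
Since $4mQ=(4Am-b^2)(4Cm-a^2)-(2Bm-ab)^2$, we have $e^2\mid4mQ$.

Equip $M=M_2(\mathbb Z_\ell)$ with the form $\deg=\det$ and the unimodular pairing
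$$\langle g,g'\rangle=\deg(g+g')-\deg g-\deg g'.$$
Let $\varphi,\psi$ be a basis of a direct summand $M_+$, with $\deg\varphi=A$, $\langle\varphi,\psi\rangle=B$ and $\deg\psi=C$. Its orthogonal complement $M_-$ has discriminant $-R$ times a unit square. Consider the equations
$$\langle g,\varphi\rangle=b,\qquad\langle g,\psi\rangle=a,\qquad\deg g=m.\tag{4}$$
For a solution $g$, the number $Q$ is half the Gram determinant of $(\varphi,\psi,g)$, and the projection of $g$ to $M_-\otimes\mathbb Q$ has degree $Q/R$.

The two linear equations define a coset $g_0+M_-$, to which we give Haar measure 1. For $Q\ne0$, define
$$\rho_\ell(a,b)=\lim_{n\to\infty}\ell^n\operatorname{meas}\{g\in g_0+M_-:\ \deg g\equiv m\ (\mathrm{mod}\ \ell^n),\ \ g\bmod\ell\in\Omega_\ell\}.$$
Here $\Omega_\ell\subset M/\ell M$ is a given set. It is all of $M/\ell M$ except in §8.2. By Fubini, $\int\rho_\ell(a,b)\,da$ is the corresponding density of the surface $\langle g,\varphi\rangle=b$, $\deg g=m$.

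**Lemma 4.** *Assume $Q\ne0$.*

*(i) If $\ell\mid c$, then $\rho_\ell\le1$.*

*(ii) If $\ell\nmid Q$ and $\Omega_\ell=M/\ell M$, then $\rho_\ell=1-\chi_R(\ell)/\ell$.*

*(iii) $\rho_\ell(\cdot,b)$ is constant on $a+\ell^{v_\ell(Q)+1}\mathbb Z_\ell$.*

*(iv) If $\ell\nmid c$, then $\rho_\ell\ll(1+v_\ell(Q))\,\ell^{v_\ell(e)/2}$.*

*Proof.* In a basis $e_1,e_2$ of $M_-$, write
$$P(y,t)=\deg(g_0+ye_1+te_2)-m=\alpha_1y^2+\alpha_2yt+\alpha_3t^2+\gamma_1y+\gamma_2t+P_0 .$$
Completing the square shows that the half-discriminant of the homogenization is
$$(4\alpha_1\alpha_3-\alpha_2^2)P_0-(\alpha_1\gamma_2^2-\alpha_2\gamma_1\gamma_2+\alpha_3\gamma_1^2)=\text{unit}\cdot Q.\tag{5}$$

(i) Here $m=1$. Modulo $\ell$, the plane $M_+$ is totally isotropic and hence equals $M_-$. A solution $g$ does not lie in this plane, so $P$ is nonconstant and linear modulo $\ell$. Apply Hensel's lemma.

(ii) By (5), the projective conic is smooth modulo $\ell$. It has $\ell+1$ points, of which $1+\chi_R(\ell)$ are at infinity.

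(iii) Put $n=v_\ell(Q)+1$. Take as $g_0$ any point with $\ell^n\mid P_0$. By (5), the valuation $k$ of the gradient there satisfies $2k+1\le n$. By Hensel's lemma, $P$ maps the ball $g_0+\ell^{k+1}M_-$ uniformly onto $\ell^{2k+1}\mathbb Z_\ell$. So the limit defining $\rho_\ell$ is attained at $n$, and it depends only on $a$ modulo $\ell^n$.

(iv) We may assume that $g_0$ is a solution, so $P_0=0$. The form on $M_-$ is primitive, since otherwise $M_+$ and $M_-$ would be the same isotropic plane modulo $\ell$. So we may take $\alpha_1$ to be a unit. On the conic, $(\partial P/\partial y)^2$ equals
$$\Pi(t)=(\alpha_2^2-4\alpha_1\alpha_3)t^2+2(\alpha_2\gamma_1-2\alpha_1\gamma_2)t+\gamma_1^2 .$$
Hence $\rho_\ell\le2\int|\Pi(t)|_\ell^{-1/2}dt$. By (5), $\operatorname{disc}\Pi$ is a unit times $16Q$. If $\ell^k$ is the content of $\Pi$, Lemma 2 gives
$$\rho_\ell\ll\ell^{k/2}\sum_{j\ge0}\min\bigl(1,\ell^{(v_\ell(16Q)-j)/2}\bigr)\ll\ell^{k/2}(1+v_\ell(Q)).$$

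It remains to prove $\ell^k\mid16e$. The leading coefficient of $\Pi$ gives $\ell^k\mid R$. The vector $g'=4\alpha_1g_0-2\gamma_1e_1$ is orthogonal to $M_-$ modulo $\ell^k$, so it is congruent to some $w\in M_+$. Since $\ell^k\mid\gamma_1^2$, the Gram matrices of $(\varphi,\psi,4\alpha_1g_0)$, $(\varphi,\psi,g')$ and $(\varphi,\psi,w)$ agree modulo $\ell^k$. All $2\times2$ minors of the last are multiples of $R$. The minors of the first include $16\alpha_1^2$ times each of the last three numbers defining $e$. ∎

Define
$$F_\ell=1\quad(\ell\mid c),\qquad F_\ell=\frac{\rho_\ell}{1-\chi_R(\ell)/\ell}\quad(\ell\nmid c).$$

## 5. Averages over Galois orbits

Let $E,E'$ have CM by orders of conductors $f,f'$ in one field $K$, of discriminant $D$. We treat two situations together.

- **$p$ is a prime that does not split in $K$, and $v_p(f)=v_p(f')=s$.** Fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. Let $M^\sigma$ be the group of homomorphisms between the supersingular reductions of $E^\sigma$ and $E'^\sigma$. Put $\Lambda=\{\varphi\in\mathrm{Hom}(E,E')[1/p]:\deg\varphi\in\mathbb Z\}$.
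- **$p=\infty$.** Put $M^\sigma=\mathrm{Hom}(H_1(E^\sigma,\mathbb Z),H_1(E'^\sigma,\mathbb Z))$, with $\deg$ the oriented determinant. Put $\Lambda=\mathrm{Hom}(E,E')$, and read $p^s$ as 1.

Each Tate module is free of rank one over the completed endomorphism ring. So $\mathrm{Hom}(E,E')\otimes\mathbb Z_\ell$ is isomorphic to the larger of the two local orders, with degree form a unit times $\ell^{|v_\ell(f/f')|}$ times the norm. It follows that $\Lambda$ is a binary lattice of discriminant
$$-R=D\operatorname{lcm}(f,f')^2/p^{2s}.$$
For finite $p$, its form is primitive at $p$, we have $v_p(R)=v_p(D)$, and $p^s\Lambda\subset\mathrm{Hom}(E,E')$. Also $\Lambda^\sigma\subset M^\sigma$, because $M^\sigma\otimes\mathbb Z_p$ contains all vectors of integral degree.

Choose a basis $\varphi,\psi$ of $\Lambda$. For $\ell\ne p$, the lattice $M_\ell=\mathrm{Hom}(T_\ell E,T_\ell E')$ and its summand $\Lambda\otimes\mathbb Z_\ell$ are as in §4. Put $F(a,b)=\prod_{\ell\ne p}F_\ell(a,b)$. If $e'$ is the prime-to-$c$ part of $e$, Lemma 4 gives
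$$F(a,b)\ll|Q|^\varepsilon\sqrt{e'}.\tag{6}$$

Let $n_\sigma(a,b)$ count the $g\in M^\sigma$ that satisfy (4) with $\varphi^\sigma,\psi^\sigma$ in place of $\varphi,\psi$, and for which $\sigma^{-1}g\sigma\in M_\ell$ reduces into $\Omega_\ell$ for all $\ell\neq p$.

**Lemma 5.** *If $Q(a,b)\ne0$, then*
$$\mathbb E\,n_\sigma(a,b)\ll\frac{F(a,b)}{\sqrt R\,L(1,\chi_R)}.$$

*Proof.* It suffices to average over $\sigma$ fixing $K$. The other coset is treated by conjugating all the data, which preserves the $\rho_\ell$.

Split $V=M^{\mathrm{id}}\otimes\mathbb Q$ into its $K$-linear part $V_+=\Lambda\otimes\mathbb Q$ and its conjugate-linear part $V_-$. These are orthogonal $K$-lines.

Let $\mathbf s$ be a finite idele of $K$ corresponding to $\sigma$. The main theorem of complex multiplication gives $K$-linear quasi-isogenies $\lambda:E\to E^\sigma$ and $\lambda':E'\to E'^\sigma$, of equal degree, such that $\sigma$ acts on the rational Tate modules as $\lambda\mathbf s^{-1}$ and $\lambda'\mathbf s^{-1}$. For $g\in M^\sigma$, put $u=\lambda'^{-1}g\lambda\in V$. Then at each $\ell\ne p$,
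$$\sigma^{-1}g\sigma=\mathbf s\,u\,\mathbf s^{-1}=u_++\mathbf t\,u_-,\qquad\mathbf t=\mathbf s/\bar{\mathbf s}.$$

If $g$ is counted by $n_\sigma(a,b)$, then $u_+$ is determined by $(a,b)$, and $\deg u_-=Q/R$. The rational points of the conic $\deg u_-=Q/R$, if there are any, form one free orbit of the norm-one group $K^1$. Moreover $\mathbf t_\ell u_-\in U_\ell$, where $U_\ell$ is the projection to $V_-\otimes\mathbb Q_\ell$ of the solution set measured by $\rho_\ell$. For finite $p$, let $U_p$ be the whole $p$-adic conic, which is compact.

By Hilbert's Theorem 90, $\mathbf t$ is Haar-distributed on $K^1\backslash\widehat K^1$, where $\widehat K^1$ denotes the finite ideles of norm one. Use self-dual measures on the completions of $V_-$, and the quotient measures on the conics. The torus $K^1$ has Tamagawa number 2, and the real conic has volume $2\pi$. Unfolding therefore gives, with $\chi=\chi_{|D|}$,
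$$\mathbb E\,n_\sigma(a,b)\le\frac{\pi}{L(1,\chi)}\prod_\ell\frac{\operatorname{vol}U_\ell}{1-\chi(\ell)/\ell}.$$

Replacing $\chi$ by $\chi_R$ leaves the right side unchanged. For $\ell\ne p$, the self-dual volume of $M_-$ is $|R|_\ell^{1/2}$, so $\operatorname{vol}U_\ell=|R|_\ell^{1/2}\rho_\ell$. The volume of $U_p$ is $1+1/p$ if $p$ is inert and $2|D|_p^{1/2}$ if $p$ ramifies, so it is at most $2|R|_p^{1/2}$. The product formula and Lemma 4(i) finish the proof. ∎

## 6. The valuation of a difference

This section applies to any two distinct singular moduli. Fix a prime $p$, and put
$$s_i=v_p(f_i),\qquad d_i=|\Delta_i|/p^{2s_i}.$$
Let $\mathcal O_i'=\mathbb Z[\omega_i]$ be the order of discriminant $-d_i$, with $\omega_i$ of trace 0 or 1. Bars denote reductions.

Call $p$ *relevant* if it splits in neither $K_i$ and, in case $K_1=K_2$, also $s_1=s_2$. For relevant $p$ and an isomorphism $g:\bar E_1^\sigma\to\bar E_2^\sigma$, let $Q(g)$ be half the Gram determinant of

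- $(\varphi^\sigma,\psi^\sigma,g)$ if $K_1=K_2$, with $\varphi,\psi$ as in §5;
- $(1,\ \omega_1^\sigma,\ g^{-1}\omega_2^\sigma g)$ if $K_1\ne K_2$.

Then $0\le Q(g)\le d_1d_2$, and $Q(g)\ne0$ if $K_1\neq K_2$. Define
$$W_p(\sigma)=\sum_{g:\,Q(g)\ne0}v_p(Q(g)),$$
a sum with at most 24 terms. Put $W_p=0$ if $p$ is not relevant.

**Lemma 6.** *For relevant $p$, we have $p\mid Q(g)$. For every $p$,*
$$v_p(x_1^\sigma-x_2^\sigma)\le\frac{12}{p-1}+2(s_1+s_2)+O(W_p(\sigma)).$$

*Proof.* Drop $\sigma$, and take good models over a sufficiently large finite extension of the Witt ring $\mathbf W$ of $\overline{\mathbb F}_p$. Let $\nu(g)$ be the largest valuation of an ideal modulo which $g$ lifts. By [GZ, Proposition 2.3],
$$v_p(x_1-x_2)=\tfrac12\sum_{g:\bar E_1\simeq\bar E_2}\nu(g).$$

*Step 1. If a nonzero multiple of $g$ lifts to characteristic zero, then $\nu(g)\le1/(p-1)$.* An ideal of larger valuation has topologically nilpotent divided powers. If $g$ lifts modulo such an ideal, it induces a map on de Rham cohomology in characteristic zero. A multiple of this map preserves the Hodge filtrations, which are direct summands, so the map itself does. By Grothendieck–Messing theory [Me], $g$ lifts. This contradicts $x_1\ne x_2$.

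Step 1 covers the $g$ with $Q(g)=0$. It also covers ordinary reduction: there an isomorphism forces $K_1=K_2$, and $\mathrm{Hom}(E_1,E_2)$ has finite index in $\mathrm{Hom}(\bar E_1,\bar E_2)$. We now assume supersingular reduction.

*Step 2. Unequal levels.* Let $\mathbf W[[u]]$ be the deformation ring of $\bar E_1$. Using $g$, regard both $E_i$ as deformations, with parameters $u_i$. Then $\nu(g)=v_p(u_1-u_2)$. By Gross's theory of quasi-canonical liftings [Gr, Proposition 5.3], for $s_i\ge1$,
$$v_p(u_i)=\frac1{p^{s_i-1}(p+1)}\quad(p\text{ inert}),\qquad v_p(u_i)=\frac1{2p^{s_i}}\quad(p\text{ ramified}).$$
For $s_i=0$ the lifting is canonical, and $v_p(u_i)\ge1/2$. So if $K_1=K_2$ and $s_1\ne s_2$, then $\nu(g)\le1/p$. This proves the lemma when $p$ is not relevant.

*Step 3. Commutators.* For quaternions $\alpha,\beta$, half the Gram determinant of $(1,\alpha,\beta)$ is $\deg(\alpha\beta-\beta\alpha)$. Thus $Q(g)$ is the degree of the commutator of $(g^{-1}\varphi,g^{-1}\psi)$ or of $(\omega_1,g^{-1}\omega_2g)$. The residue field of $\mathrm{End}(\bar E_1)$ at $p$ is commutative, so $p\mid Q(g)$.

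Multiply the two elements by $p^{s_1}$ and $p^{s_2}$ respectively. They then lift modulo the ideal of valuation $\nu(g)$. Their commutator acts as zero on the rank-one Lie algebra, so its degree lies in that ideal. Hence
$$\nu(g)\le v_p(Q(g))+2(s_1+s_2).\tag{7}$$

*Step 4. Several isomorphisms.* A term with $Q(g)\ne0$ and $\nu(g)<1$ is at most $v_p(Q(g))$. So we are done if at most one pair $\pm g$ has $\nu(g)\ge1$.

Otherwise an automorphism $\zeta\ne\pm1$ of $\bar E_1$ lifts to $E_1$ modulo $p$. Then the series $\zeta^*u-u$ has valuation at least 1 at $u_1$. This series is nonzero modulo $p$, since the generic curve in characteristic $p$ has only the automorphisms $\pm1$. Its order of vanishing modulo $p$ is absolutely bounded: it is 1 for $p\ge5$, where $\zeta$ has order prime to $p$, and there are finitely many cases with $p\le3$.

Hence $v_p(u_1)\gg1$, and Step 2 gives $s_1=O(1)$. Likewise $s_2=O(1)$. Now (7) gives $\nu(g)\ll v_p(Q(g))$ whenever $Q(g)\ne0$. ∎

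## 7. Two curves with the same CM field

Put $w_p=p^{-1/4}$ if $p\mid\Delta_1\Delta_2$, and $w_p=1/p$ otherwise. Write $\operatorname{dist}$ for hyperbolic distance on $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$.

**Proposition 7.** *Let $E,E',p$ be as in §5, with $K\in\{K_1,K_2\}$ and $X^\eta\le R\le X^2$.*

*(a) If $p$ is finite, the function $W_p$ of the pair $(E,E')$ satisfies $\mathbb E\,W_p\ll\Theta(w_p+X^{-\delta})$.*

*(b) If $p=\infty$, then $\mathbb P\bigl(0<\operatorname{dist}(E^\sigma,E'^\sigma)<2X^{-1/100}\bigr)\ll HX^{-\delta}$.*

*Proof.* Take $m=1$ and a reduced basis, so that $|B|\le A\le C$ and $AC\asymp R$. Let $\mathcal B$ be the set of integer pairs with $|a|\le3\sqrt C$, $|b|\le3\sqrt A$ and $Q\ne0$. On $\mathcal B$ we have $|Q|\ll R$.

**A second moment.** The number $e'$ in (6) divides $R$ and is $O(\sqrt R)$. Suppose $\ell^j\mid e'$. Then $A$ or $C$ is an $\ell$-adic unit. So the congruences $b^2\equiv4A$, $a^2\equiv4C$, $ab\equiv2B$ have $O(1)$ solutions modulo $\ell^j$. Therefore
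$$\sum_{\mathcal B}F^2\ll R^\varepsilon\sum_{k\mid R,\ k\ll\sqrt R}k\Bigl(\frac{\sqrt A}k+1\Bigr)\Bigl(\frac{\sqrt C}k+1\Bigr)\ll R^{1/2+2\varepsilon}.$$

Call a subset of $\mathcal B$ *negligible* if it has $O(\sqrt R\,X^{-\delta})$ elements. By Cauchy–Schwarz and Lemmas 1(a) and 5, a negligible set contributes $O(\Theta X^{-\delta})$ to $\sum\mathbb E\,n_\sigma(a,b)$, after decreasing $\delta$. This remains true with weights of size $O(\log X)$.

**Proof of (b).** Suppose that the distance is $\varrho$, with $0<\varrho<r=2X^{-1/100}$. Choose periods $z,z'$ at distance $\varrho$. The map $g$ given by $1\mapsto1$, $z\mapsto z'$ has degree 1. Its linear and conjugate-linear parts have degrees $\cosh^2(\varrho/2)$ and $-\sinh^2(\varrho/2)$.

So $n_\sigma(a,b)\ge1$ for some $(a,b)\in\mathcal B$ with $|Q|\le r^2R$. For each $b$, this inequality confines $a$ to two intervals of length $O(r\sqrt C)$. Since $\sqrt C\gg R^{1/4}$, these pairs form a negligible set.

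**Proof of (a).** We have
$$\mathbb E\,W_p=\sum_{Q(a,b)>0,\ p\mid Q(a,b)}v_p(Q)\,\mathbb E\,n_\sigma(a,b).$$
These pairs lie in $\mathcal B$ and have $d=4A-b^2>0$.

*The content on a line.* Let $c_b$ be the content of $Q(\cdot,b)$. Suppose $\ell\nmid c$ and $\ell^k\mid c_b$, with $k\ge1$. Then $\ell^k$ divides $A$, $Bb$ and $B^2+Cb^2$. This forces $\ell\mid b$, $\ell\mid B$ and $\ell\nmid C$. Comparing valuations shows that $\ell^k$ divides $B^2$ and $b^2$. So the prime-to-$c$ part of $c_b$ divides $\gcd(R,d)$.

In particular $v_p(c_b)\le v_p(D)\le3$, and $p\mid c_b$ implies that $p$ divides $D$, $A$ and $b$. The latter happens for $O(\sqrt{A/p})$ values of $b$.

*Discarding negligible sets.* If $p>R^{1/1000}$, the pairs with $p\mid Q$ number $O(\sqrt R\,(p^{-1/2}+R^{-1/4}))$, and we are done. So assume $p\le R^{1/1000}$.

For each divisor $k\le4A$ of $R$, Lemma 2 shows that $k\mid d$ for $O(R^\varepsilon\sqrt{A/k})$ values of $b$. Hence the lines with $\gcd(R,d)>R^{1/1000}$ form a negligible set.

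*Sieving.* On each remaining line, apply Lemma 3 with
$$T=6\sqrt C,\qquad P=Q(\cdot,b)/c_b,\qquad q=6p\gcd(R,d),\qquad F_p=v_p(Q).$$
Its hypotheses hold with an absolute $\kappa$, by Lemma 4, the bound on $c_b$, and $e\mid\gcd(R,d)$. The union of the exceptional sets is negligible. By Lemma 2,
$$\mu_p=v_p(c_b)+O(1/p).$$

For $\ell\ne p$, choose symplectic bases in which $\varphi=\mathrm{diag}(1,A)$. The surface $\langle g,\varphi\rangle=b$, $\deg g=1$ becomes $yz=-(At^2-bt+1)$. The density of $yz=n$ is $(1-1/\ell)(1+v_\ell(n))$. So
$$\int\rho_\ell(a,b)\,da=\Bigl(1-\frac1\ell\Bigr)\int\bigl(1+v_\ell(At^2-bt+1)\bigr)dt\le1+\xi_\ell(b).$$
Here $\xi_\ell(b)=3/\ell$ if $\ell\mid d$, by Lemma 2. If $\ell\nmid d$, then $\xi_\ell(b)=(r_\ell(b)-1)/\ell$, where $r_\ell(b)$ is the number of roots of $At^2-bt+1$ modulo $\ell$.

For $\ell\mid c$ we have $\xi_\ell\ge0$. Thus $\mu_\ell\le(1+\xi_\ell(b))/(1-\chi_R(\ell)/\ell)$ for all $\ell\ne p$. Put $G(b)=\prod_{\ell\le T}(1+\xi_\ell(b))$. Lemmas 3 and 5 give
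$$\mathbb E\,W_p\ll\frac{\theta(R,T)}{\sqrt A}\sum_{|b|<2\sqrt A}\Bigl(\frac1p+v_p(c_b)\Bigr)G(b)+\Theta X^{-\delta}.$$
By Lemma 1(a) and Cauchy–Schwarz, it now suffices to prove
$$\sum_{|b|<2\sqrt A}G(b)^2\ll\sqrt A.\tag{8}$$

*Proof of (8).* For $\ell>4A$ we have $\xi_\ell(b)=\chi_d(\ell)/\ell$. By Lemma 1(c), these primes contribute $O(1)$ to $G(b)$. So we may assume that $A$ is large, and with $L=\log A$ we have $G(b)\ll L^3$. The primes in $(L/10,L^6]$ and in $(A^{1/8},4A]$ also contribute $O(1)$.

The function $\xi_\ell$ has period $\ell$ and satisfies $|\xi_\ell|\le3/\ell$. Its mean is $O(\ell^{-2})$, because $\sum_{b\bmod\ell}r_\ell(b)=\ell-1$ and $\ell\mid d$ for at most two classes $b$. Expanding the square shows that
$$Y(b)=\sum_{L^6<\ell\le A^{1/8}}\xi_\ell(b)$$
has mean square $O(L^{-6}+A^{-1/4})$ on $|b|<2\sqrt A$. Hence the $b$ with $Y(b)>1$ contribute $O(\sqrt A)$ to (8).

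For the other $b$, we have $G(b)^2\ll\prod_{\ell\le L/10}(1+\xi_\ell(b))^2$. This function has period at most $A^{1/5}$ and mean $\prod(1+O(\ell^{-2}))\ll1$. ∎

## 8. The contribution of a prime

Return to the pair $x_1,x_2$, and put $m_p=\mathbb E\,v_p(x_1^\sigma-x_2^\sigma)$.

**Proposition 8.** *If $\max(d_1,d_2)\ge X^\eta$, then*
$$m_p\le2(s_1+s_2)+O\bigl(\Theta(w_p+X^{-\delta})\bigr).$$

If $p$ is not relevant, this follows from Lemma 6. If $p$ is relevant and $K_1=K_2$, it follows from Lemma 6 and Proposition 7, since $R\ge\max d_i$. So assume that $p$ is relevant, $K_1\ne K_2$, and $d_1\ge d_2$.

Put
$$\Gamma_1=\mathrm{Gal}(\overline{\mathbb Q}/K_2^{\rm ab}),\qquad\Gamma_2=\mathrm{Gal}(\overline{\mathbb Q}/K_1^{\rm ab}).$$
Both groups fix all roots of unity, and hence both fields $K_i$. The group $\Gamma_1$ fixes every conjugate of $x_2$, and $\Gamma_2$ fixes every conjugate of $x_1$. For an order $\mathcal O\subset K_i$ of discriminant $-n$,
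$$\#\,\mathrm{image}(\Gamma_i\to\mathrm{Pic}\,\mathcal O)\gg2^{-\omega(n)}\sqrt n\,L(1,\chi_n).\tag{9}$$

To see this, recall that the ring class field has Galois group $\mathrm{Pic}\,\mathcal O\rtimes\mathbb Z/2$ over $\mathbb Q$. The absolute Galois group of the other quadratic field maps onto a subgroup that contains an element acting by inversion, together with a subgroup $P'\subset\mathrm{Pic}\,\mathcal O$ of index at most 2. The image of its closed commutator subgroup $\Gamma_i$ therefore contains $P'^2$. Genus theory and the class number formula give (9).

### 8.1. The case $d_2>d_1^{1/10000}$

By Lemma 6, $V=\max_\sigma v_p(x_1^\sigma-x_2^\sigma)$ is $O(\log X)$. The kernel
$$k(y,y')=\min(v_p(y-y'),V)=\int_0^V\mathbf 1[v_p(y-y')>t]\,dt$$
is positive semidefinite, since each integrand is the indicator of an equivalence relation. So for each $\sigma$, averaging over independent $\tau_i,\tau_i'\in\Gamma_i$,
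$$2\operatorname{avg}k(x_1^{\sigma\tau_1},x_2^{\sigma\tau_2})\le\sum_{i=1}^2\operatorname{avg}k(x_i^{\sigma\tau_i},x_i^{\sigma\tau_i'}).$$

Now average over $\sigma$. The pair on the left is the conjugate of $(x_1,x_2)$ by $\sigma\tau_1\tau_2$, so the left side becomes $2m_p$.

On the right, a pair $x_i^{\tau_i}\ne x_i^{\tau_i'}$ contributes at most $4s_i+O(\Theta(w_p+X^{-\delta}))$, by Lemma 6 and Proposition 7 with $R=d_i\ge X^{\eta/10000}$. Equal pairs contribute $V/\#(\Gamma_ix_i)$, which is $O(\Theta X^{-\delta})$ by (9) and Lemma 1(a). This proves the proposition in this case.

### 8.2. The case $d_2\le d_1^{1/10000}$

Apply §5 with $E=E'=E_1$, $\varphi=1$ and $\psi=\omega_1$. Take $m=\deg\omega_2$ and $b=\operatorname{tr}\omega_2$. Then $A=c=1$, $R=d_1$ and $d=d_2$. For $\ell\mid d$ with $\ell\ne p$, put
$$\Omega_\ell=\{\iota^{-1}\omega_2\iota:\ \iota:E_1[\ell]\simeq E_2[\ell]\text{ preserves the Weil pairing}\}.$$
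This is one $\mathrm{SL}_2(\mathbb F_\ell)$-conjugacy class of nonscalar matrices with a repeated eigenvalue.

Fix $\sigma$, and let $\tau\in\Gamma_2$, so that $E_1^{\sigma\tau}=E_1^\sigma$. An isomorphism $g:\bar E_1^\sigma\to\bar E_2^{\sigma\tau}$ gives an endomorphism $\beta=g^{-1}\omega_2^{\sigma\tau}g$. Since $\tau$ fixes roots of unity, $(\sigma\tau)^{-1}g\sigma$ preserves the Weil pairing. Hence $\beta$ is counted by $n_\sigma(a,b)$ for some $a$, and $Q(g)=Q(a,b)$.

We claim that $\beta$ determines the image of $\tau$ in $\mathrm{Pic}\,\mathcal O_2'$. If $\tau$ and $\tau'$ give the same $\beta$, there is an isomorphism $\bar E_2^{\sigma\tau}\to\bar E_2^{\sigma\tau'}$ that intertwines $\omega_2$. Attach $\mathbf s$ and $\lambda$ to $\sigma\tau'\tau^{-1}\sigma^{-1}$ as in Lemma 5. Since $K_2$ is its own centralizer, the isomorphism is $\lambda\alpha$ for some $\alpha\in K_2^\times$.

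Its action on Tate modules shows that $\mathbf s_\ell\alpha$ is a unit of $\mathcal O_2'\otimes\mathbb Z_\ell$ for $\ell\ne p$. Its degree is 1, so $\mathbf s_p\alpha$ has unit norm. As $p$ does not split and $\mathcal O_2'$ is maximal at $p$, this element is also a unit. So $\mathbf s$ is trivial in $\mathrm{Pic}\,\mathcal O_2'$, proving the claim.

For each $\tau$, at most six $g$ give the same $\beta$. Averaging over $\tau$ and $\sigma$, and using (9) and Lemma 5, we obtain
$$\mathbb E\,W_p\ll\frac{2^{\omega(d)}}{\sqrt{Rd}\;L(1,\chi_R)L(1,\chi_d)}\sum_{a:\,Q(a,b)>0}v_p(Q)\,F(a,b).\tag{10}$$

Here $a$ lies in an interval of length $T=4\sqrt{Cm}\asymp\sqrt{Rd}$. By (6), $F\ll R^\varepsilon\sqrt d$. Also $\sqrt d\,L(1,\chi_d)\gg1$. So any set of $O(TR^{-1/500})$ values of $a$ contributes
$$O(Hd\,R^{-1/500+\varepsilon})=O(\Theta X^{-\delta})$$
to (10). The polynomial $Q(\cdot,b)$ has leading coefficient $-1$, so $p\mid Q$ for $O(T/p+1)$ values of $a$. This settles the case $p>R^{1/500}$.

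For smaller $p$, apply Lemma 3 with $P=Q(\cdot,b)$, $q=6pd$ and $F_p=v_p(Q)$. Its exceptional set is covered by the preceding bound, and $\mu_p\ll1/p$.

For $\ell\ne p$, the surface of matrices with trace $b$ and determinant $m$ is smooth at nonscalar points modulo $\ell$. Counting these points gives
$$\int\rho_\ell\,da=1+\frac{\chi_d(\ell)}\ell\quad(\ell\nmid d),\qquad\int\rho_\ell\,da=\frac{\#\Omega_\ell}{\ell^2}=\frac{\ell^2-1}{2\ell^2}\quad(\ell\mid d,\ \ell\text{ odd}).$$
The factor at 2 is $O(1)$. The factors at $\ell\mid d$ cancel $2^{\omega(d)}$ in (10), up to a constant. Therefore
$$\mathbb E\,W_p\ll\frac{\theta(R,T)\,\theta(d,T)}p+\Theta X^{-\delta}.$$
Lemmas 1(b) and 6 complete the proof of Proposition 8. ∎

## 9. The size of the norm

**Proposition 9.** *For large $X$, we have $\mathbb E\log|x_1^\sigma-x_2^\sigma|\ge0.96H$.*

*Proof.* If two points of the modular curve have invariants $j,j'$ and distance $\varrho>0$, then
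$$\log|j-j'|\ge\max(\log^+|j|,\log^+|j'|)-3\log^+(1/\varrho)-O(1).\tag{11}$$
On a compact set this holds because $j$ has ramification index at most 3. Near the cusp, $1/j$ is a local coordinate in $e^{2\pi iz}$, so
$$\frac{|j-j'|}{\max(|j|,|j'|)}\asymp\min\Bigl(1,\ \min_{n\in\mathbb Z}|z-z'-n|\Bigr)\gg\min(1,\varrho).$$
If one invariant is bounded and the other is much larger, (11) is immediate.

Now put $\varrho=\operatorname{dist}(E_1^\sigma,E_2^\sigma)$. For roots of forms $[a_i,b_i,c_i]$, the distance satisfies
$$\cosh\varrho=\frac{2a_1c_2+2a_2c_1-b_1b_2}{\sqrt{\Delta_1\Delta_2}}.$$
Since $\varrho>0$, this gives $\sinh\varrho\ge1/X$.

Let $r=X^{-1/100}$. We claim that $\mathbb P(\varrho<r)\ll HX^{-\delta}$. If $K_1=K_2$, this is Proposition 7(b).

Otherwise, say $|\Delta_1|=X$. Let $\pi(\sigma)$ be the proportion of $\tau\in\Gamma_1$ for which $E_1^{\sigma\tau}$ is within $r$ of $E_2^\sigma$. Then $\mathbb P(\varrho<r)=\mathbb E\,\pi$. Also $\pi(\sigma)^2$ is at most the proportion of $(\tau,\tau')$ with $\operatorname{dist}(E_1^{\sigma\tau},E_1^{\sigma\tau'})<2r$. Proposition 7(b) bounds the distinct pairs, and (9) with Lemma 1(a) bounds the equal ones. So $\mathbb E\,\pi^2\ll HX^{-\delta}$, and the claim follows by Cauchy–Schwarz.

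Thus $\mathbb E\log^+(1/\varrho)\le\frac1{100}\log X+O(HX^{-\delta}\log X)$. Since $h(x_i)=\mathbb E\log^+|x_i^\sigma|$ and $H\ge\log X$, averaging (11) proves the proposition. ∎

## 10. Proof of the Theorem

We have $m_p=v_p(N)/[\mathbb Q(x_1,x_2):\mathbb Q]$. So Proposition 9 gives
$$\sum_pm_p\log p\ge0.96H.\tag{12}$$

Fix $0<\eta<1/2$. If $\max(d_1,d_2)<X^\eta$ for a prime $p$, then a power of $p$ exceeding $X^{1/2}$ divides $X$. So there is at most one such prime. For it,
$$W_p\log p\le24\log(d_1d_2)\le48\eta\log X.$$
By Lemma 6, we can choose $\eta$ to be an absolute constant so small that this prime satisfies
$$m_p\log p\le2(s_1+s_2)\log p+H/100.$$

If $p>X^2$, then $s_1=s_2=0$ and $W_p=0$, so $m_p\le12/(p-1)$. To all remaining primes we apply Proposition 8. We have the elementary bounds
$$\sum_{p\in S}\frac{\log p}p\ll\log(\#S+2),\qquad\sum_{p\mid\Delta_1\Delta_2}\frac{\log p}{p^{1/4}}\ll(\log X)^{3/4}.$$
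Together these give
$$\sum_{p\in S}m_p\log p\le2\log(f_1f_2)+\frac H{100}+O\left(H\Bigl(\frac{\log(\#S+2)}{\log X}+\frac1{(\log X)^{1/4}}+\frac{\#S}{X^\delta}\Bigr)\right).$$

Suppose $X\ge(\#S+2)^{C_0}$, where $C_0$ is a sufficiently large effective absolute constant. Then $X$ is large, and (3) shows that the right side is at most $0.7H$. Subtracting from (12),
$$\frac{\log N'}{[\mathbb Q(x_1,x_2):\mathbb Q]}=\sum_{p\notin S}m_p\log p\ge\frac H4\ge\frac{\log X}4.\qquad∎$$

## References

[ALWX] E. Assing, Y. Li, T. Wang, J. Xia, *Isogenies of CM elliptic curves*, arXiv:2503.05685.

[BHK] Yu. Bilu, P. Habegger, L. Kühne, *No singular modulus is a unit*, Int. Math. Res. Not. (2020); arXiv:1805.07167.

[Ca] F. Campagna, *Effective bounds on differences of singular moduli that are S-units*, Math. Proc. Cambridge Philos. Soc. 174 (2023); arXiv:2102.06396.

[CP] A. C. Cojocaru, M. Papikian, *The growth of the discriminant of the endomorphism ring of the reduction of a rank 2 generic Drinfeld module*, arXiv preprint (2020).

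[ELMV] M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh, *The distribution of closed geodesics on the modular surface, and Duke's theorem*, Enseign. Math. 58 (2012).

[Gr] B. Gross, *On canonical and quasi-canonical liftings*, Invent. Math. 84 (1986).

[GZ] B. Gross, D. Zagier, *On singular moduli*, J. reine angew. Math. 355 (1985).

[Ha] P. Habegger, *Singular moduli that are algebraic units*, Algebra Number Theory 9 (2015).

[HMR] S. Herrero, R. Menares, J. Rivera-Letelier, *There are at most finitely many singular moduli that are S-units*, Compos. Math. 160 (2024); arXiv:2102.05041.

[Kh] I. Khayutin, *Joint equidistribution of CM points*, Ann. of Math. 189 (2019).

[Li] Y. Li, *Singular units and isogenies between CM elliptic curves*, Compos. Math. 157 (2021).

[Me] W. Messing, *The crystals associated to Barsotti–Tate groups*, Lecture Notes in Math. 264 (1972).

[MV] H. Montgomery, R. Vaughan, *Multiplicative Number Theory I*, Cambridge Univ. Press (2007).

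[Na] M. Nair, *Multiplicative functions of polynomial values in short intervals*, Acta Arith. 62 (1992).

[Sc] R. Schoof, *The exponents of the groups of points on the reductions of an elliptic curve*, Progr. Math. 89 (1991).

[Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980).
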